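\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Back}{\mathsf{Back}}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Nonaspherical Manifolds with Torsion-Free Homotopy Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Aspherical manifold, torsion in homotopy groups, rational space, Poincar\'e duality group, direct limit, infinitely generated abelian group.}
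\subjclass[2020]{Primary 55Q52; Secondary 57P10, 20J05.}

\begin{abstract}
We construct closed manifolds that are not aspherical although none of their homotopy groups contains torsion. Thus, simple connectivity cannot be dropped from the theorem of Serre and McGibbon--Neisendorfer on torsion in the homotopy of finite complexes, even if one asks for torsion at a single unspecified prime. The fundamental groups of our manifolds have finite classifying spaces, and they satisfy Poincar\'e duality over every field of positive characteristic but not over $\Q$. We also obtain a finitely presented group that is of type $FP$ over every field of positive characteristic but not over $\Q$. All of these examples come from a nonzero rational vector space with a finite free resolution over an integral group ring. It is the direct limit of an endomorphism that simulates a small recursive machine.
\end{abstract}

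\maketitle

\section{Introduction}\label{sec:intro}

This paper proves the following theorem, which shows that asphericity of a closed manifold cannot be detected with finite coefficients.

\begin{maintheorem}
In each dimension $d\geq 31$, there is a closed, orientable manifold $Y$ that is not aspherical and all of whose homotopy groups are torsion-free. The universal cover of $Y$ is $\F_p$-acyclic for every prime $p$, and $\pi_j(Y)$ is a rational vector space for every $j\geq2$.
\end{maintheorem}

Serre~\cite{serre} conjectured, and McGibbon and Neisendorfer~\cite{mn} proved using Miller's solution of the Sullivan conjecture~\cite{miller}, that a simply connected, finite-dimensional complex with nonzero reduced mod $p$ homology has $p$-torsion in infinitely many homotopy groups. A nonzero finitely generated abelian group is nonzero modulo some prime. So, a simply connected finite complex with torsion-free homotopy groups is contractible.

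For an arbitrary fundamental group, the corresponding statement would be that torsion-free homotopy forces asphericity. The universal cover is still finite-dimensional, but its homology need not be finitely generated. For example, attach a $3$-cell to $S^1\vee S^2$ along
\[
t-r\in\Z[t^{\pm1}]=\pi_2(S^1\vee S^2),\qquad r\geq2.
\]
The only nonzero reduced homology group of the universal cover is $\Z[1/r]$, and the homotopy groups have no $p$-torsion for $p$ dividing $r$. In this way, one may remove any finite set of primes. That leaves the question: \emph{If a finite complex is not aspherical, must some homotopy group contain torsion at some prime?} The answer is affirmative for virtually polycyclic fundamental groups, by a theorem of Hall~\cite{hall} (see Appendix~\ref{app}). To our knowledge, the general case had not been decided. The Main Theorem answers it in the negative.

The difficulty is algebraic. Hall~\cite{hall} showed that a nonzero rational vector space can be finitely generated over an integral group ring. Finite generation, or even finite presentation, controls the homology of a universal cover in one degree only. We must control every degree at once, with finitely many cells. The following theorem does so.

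\begin{theorem}\label{thm:module}
There are a group $\Gamma$ of type $F$ and a $\Z\Gamma$-module $M$ such that $M$ is a nonzero rational vector space and has a resolution of length at most $7$ by finitely generated free $\Z\Gamma$-modules.
\end{theorem}

To prove it, we first find a module $V$ that has a finite free resolution and satisfies $V\cong V\oplus V$. As in the work of Leavitt~\cite{leavitt}, the elements of such a module behave like infinite words, to which letters may be added and from which they may be removed. So, an endomorphism of a sum of copies of $V\otimes V$ can simulate a machine with two stacks. Our machine multiplies by every positive integer sooner or later, whatever its starting configuration. Consequently, every element of the direct limit has infinite height at every prime. The device that makes the starting configuration irrelevant is to replace searches by recursive calls. It is due to Hooper~\cite{hooper}, and our machine resembles the small aperiodic machines of~\cite{bcn} and~\cite{cot}. Grabowski~\cite{grabowski} encoded Turing machines in group rings by a different method, in his study of $\ell^2$-Betti numbers. We pass from the module to a finite complex by the method of Wall~\cite{wall}, and from there to a closed manifold by the reflection trick of Davis~\cite{davis83,davis}.

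Theorem~\ref{thm:module} also bears on the way homological properties of groups depend on the field of coefficients. Such dependence is familiar from Coxeter groups~\cite{dl} and Bestvina--Brady groups~\cite{bb}. Those examples are governed by finite complexes, so a property of this kind that holds over some $\F_p$ also holds over $\Q$. R.~Kropholler~\cite{kropholler} constructed groups of type $FP_2$ over all fields but not over $\Z$. The next two theorems separate $\Q$ from all the finite fields together.

\begin{theorem}\label{thm:pd}
There is a group of type $F$ that is a Poincar\'e duality group over every field of positive characteristic, but is not a duality group over $\Q$ or over $\Z$.
\end{theorem}

\begin{theorem}\label{thm:fp}
There is a finitely presented group that is of type $FP$ over every field of positive characteristic, but is not of type $FP_9$ over $\Q$.
\end{theorem}

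We have not tried to make the dimensions small. The lowest case is of particular interest.

\begin{question}
Is every closed $4$-manifold with torsion-free homotopy groups aspherical?
\end{question}

By Poincar\'e duality, an orientable counterexample with fundamental group $G$ would have $H^2(G;\Z G)\cong\pi_2$ a nonzero rational vector space. Whether $H^2(G;\Z G)$ is free abelian for every finitely presented group is an old problem about cohomology at infinity; see Mihalik~\cite{mihalik}.

\begin{question}
Is every finite complex with solvable fundamental group and torsion-free homotopy groups aspherical?
\end{question}

The paper is organized as follows. Section~\ref{sec:conventions} fixes conventions and collects standard facts. Section~\ref{sec:double} constructs the module $V$. Section~\ref{sec:machine} defines and analyzes the machine. Section~\ref{sec:rational} linearizes the machine and proves Theorem~\ref{thm:module}. Section~\ref{sec:moore} realizes $M$ by a finite complex. Section~\ref{sec:main} proves the Main Theorem and Theorems~\ref{thm:pd} and~\ref{thm:fp}. Appendix~\ref{app} records two restrictions on finite complexes with torsion-free homotopy groups.

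\section{Conventions, Resolutions, and Rational Spaces}\label{sec:conventions}

\subsection{Conventions}

Finite complexes and closed manifolds are connected. The universal cover of $X$ is denoted $\wt X$. Modules are left modules. Homology and tensor products are taken over $\Z$ unless indicated otherwise. A group is of \emph{type $F$} if it is the fundamental group of a finite aspherical complex.

Let $k$ be a field. A group $G$ is of \emph{type $FP$ over $k$} if the trivial $kG$-module $k$ has a finite resolution by finitely generated projective modules. It is of \emph{type $FP_n$ over $k$} if $k$ has a projective resolution that is finitely generated in degrees at most $n$. If $G$ is a duality group over $k$, then $H^*(G;kG)$ is concentrated in one degree, and likewise over $\Z$. A group of type $FP$ over $k$ is a \emph{Poincar\'e duality group over $k$} if $H^*(G;kG)$ is one-dimensional. See Brown~\cite[Ch.~VIII]{brown}.

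\begin{fact}[{\cite[\S\S 6.1, 7.3]{geoghegan}}]\label{fact:rebuild}
Let $G$ act on a CW complex $\Sigma$, permuting the cells with finitely many orbits. Suppose that the stabilizer of each cell fixes it pointwise and is of type $F$. Then, there are a free $G$-CW complex $\Sigma'$ with finitely many orbits of cells and a $G$-map $\Sigma'\to\Sigma$ that is a homotopy equivalence.
\end{fact}

\subsection{Resolutions}

A \emph{finite free resolution of length at most $\ell$} of a $\Z G$-module $V$ is an exact sequence
\[
0\to F_\ell\to\cdots\to F_0\to V\to0
\]
in which each $F_j$ is a finitely generated free $\Z G$-module.

\begin{lemma}\label{lem:res}
Let $V$ be a $\Z G$-module with a finite free resolution of length at most $\ell$.
\begin{enumerate}
\item If $G\leq G'$, then $\Z G'\otimes_{\Z G}V$ has a finite free resolution of length at most $\ell$ over $\Z G'$.
\item If $V$ is torsion-free, then $V\otimes V$ has a finite free resolution of length at most $2\ell$ over $\Z[G\times G]$.
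\item The cokernel of an injective endomorphism of $V$ has a finite free resolution of length at most $\ell+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_*$ be the given resolution. For (1), use $\Z G'\otimes_{\Z G}F_*$. For (2), use $F_*\otimes F_*$ and the K\"unneth theorem. For (3), lift the endomorphism to $F_*$ and take the mapping cone.
\end{proof}

\subsection{Rational spaces}

An abelian group is a rational vector space if and only if multiplication by each prime is bijective. A simply connected CW complex is \emph{rational} if it satisfies the following equivalent conditions.

\begin{fact}\label{fact:rational}
For a simply connected CW complex $Z$, the following are equivalent.
\begin{enumerate}
\item $\wt H_*(Z;\F_p)=0$ for every prime $p$.
\item Each $\wt H_j(Z)$ is a rational vector space.
\item Each $\pi_j(Z)$ is a rational vector space.
\end{enumerate}
\end{fact}

The first two conditions are equivalent by the Bockstein sequence. For the last two, see~\cite[Thm.~9.3]{fht}.

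\section{A Module Isomorphic to Its Double}\label{sec:double}

Let $A$ be the free abelian group with basis $a,z,s$. Define the multiple HNN extension
\[
\Gamma_0=\left\langle A,t,u \mid tat^{-1}=a^2,\ uau^{-1}=az,\ \text{$z$ and $s$ are central}\right\rangle.
\]
Each stable letter acts on $A$ by an injective endomorphism. So, $A$ embeds in $\Gamma_0$, and $\Gamma_0$ is the fundamental group of a finite aspherical $4$-complex, namely a $3$-torus with two copies of $T^3\times[0,1]$ attached.

Set $\Lambda=\Z[1/2]$. For a subgroup $A'\leq\Gamma_0$ and a homomorphism $\psi:A'\to\Lambda^\times$, let $\Lambda_\psi$ denote $\Lambda$ with $A'$ acting through $\psi$, and define
\[
I(A',\psi)=\Z\Gamma_0\otimes_{\Z A'}\Lambda_\psi.
\]
Define $\chi_+,\chi_-:A\to\Lambda^\times$ by
\[
\chi_\pm(a)=\pm1,\qquad \chi_\pm(z)=-1,\qquad \chi_\pm(s)=2,
\]
and let $V=I(A,\chi_+)$. As an abelian group, $V$ is a nonzero direct sum of copies of $\Lambda$.

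\begin{proposition}\label{prop:double}
The $\Z\Gamma_0$-module $V$ has a finite free resolution of length at most $3$, and $V\cong V\oplus V$.
\end{proposition}

\begin{proof}
The module $\Lambda_{\chi_+}$ is the quotient of the Laurent polynomial ring $\Z A$ by the regular sequence $a-1$, $z+1$, $s-2$. The Koszul complex resolves it, so Lemma~\ref{lem:res}(1) gives the first claim.

For $g\in\Gamma_0$, the map $x\otimes\lambda\mapsto xg^{-1}\otimes\lambda$ is an isomorphism from $I(A',\psi)$ to $I(gA'g^{-1},\psi^g)$, where $\psi^g(gbg^{-1})=\psi(b)$. Let $A_2=\langle a^2,z,s\rangle$. Taking $g=t$ and then $g=u$, we get
\begin{equation}\label{eq:conj}
V\cong I(A_2,\chi_+|_{A_2})\qquad\text{and}\qquad V\cong I(A,\chi_-).
\end{equation}
Indeed, $\chi_+^t(a^2)=1$, while $\chi_+^u(az)=1$ and $\chi_+^u(z)=-1$.

Inducing $\Lambda_{\chi_+}$ from $A_2$ to $A$ gives $\Lambda[a]/(a^2-1)$, with $z$ and $s$ acting as $-1$ and $2$. As $2$ is a unit of $\Lambda$, this module is $\Lambda_{\chi_+}\oplus\Lambda_{\chi_-}$. Inducing further to $\Gamma_0$ gives
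\[
I(A_2,\chi_+|_{A_2})\cong I(A,\chi_+)\oplus I(A,\chi_-).
\]
The second claim now follows from~\eqref{eq:conj}.
\end{proof}

It follows that $V\cong V^4$. We fix four injective $\Z\Gamma_0$-endomorphisms $o,x_0,x_1,y$ of $V$ such that
\begin{equation}\label{eq:letters}
V=oV\oplus x_0V\oplus x_1V\oplus yV.
\end{equation}
We call them \emph{letters}, and we read a finite word in the letters as a composite. For each $L$, the module $V$ is the direct sum of the submodules $\alpha V$, where $\alpha$ runs over the words of length $L$.

\section{A Recursive Machine}\label{sec:machine}

This section is purely combinatorial. We use three symbols: the \emph{blank} $o$ and the \emph{markers} $x$ and $y$. The symbols $m$ and $m'$ always denote markers. A \emph{configuration} is an expression $\Out(\alpha,\beta)$ or $\Back(\alpha,\beta)$, where $\alpha$ and $\beta$ are right-infinite words in $o,x,y$. Exactly one of the following rules applies to each configuration.
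\begin{align}
\Out(o\alpha,\beta)&\to\Out(\beta,x\alpha)\tag{R1}\label{r1}\\
\Out(m\alpha,\beta)&\to\Back(m\alpha,\beta)\tag{R2}\label{r2}\\
\Back(\alpha,o\beta)&\to\Out(\beta,y\alpha)\tag{R3}\label{r3}\\
\Back(\alpha,x\beta)&\to\Out(\beta,o\alpha)\tag{R4}\label{r4}\\
\Back(\alpha,y\beta)&\to\Back(o\beta,\alpha)\tag{R5}\label{r5}
\end{align}
So, each configuration begins a unique infinite \emph{run}. A \emph{call of size $n$} is a step that uses~\eqref{r1} or~\eqref{r3} and whose result has the form $\Out(o^nm\alpha,m'\beta)$.

Informally, after such a call the machine moves the $n$ blanks to the other word one at a time, and then moves them back. With each move, it calls itself on the blanks that lie on the other word. The marker written during a call records where to resume. Define integers $\ell_n$ for $n\geq 0$ by
\[
\ell_n=1+2\sum_{k<n}(\ell_k+2).
\]

\begin{lemma}\label{lem:rounds}
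For all $n\geq0$, all markers $m,m'$, and all words $\alpha,\beta$, the machine passes
\begin{alignat}{2}
&\text{from }\Out(o^nm\alpha,m'\beta)\text{ to }\Back(o^nm\alpha,m'\beta)&&\quad\text{in $\ell_n$ steps,}\label{eq:call}\\
&\text{from }\Out(o\alpha,o^nm\beta)\text{ to }\Out(\alpha,o^{n+1}m\beta)&&\quad\text{in $\ell_n+2$ steps,}\label{eq:outround}\\
&\text{from }\Back(\alpha,o^{n+1}m\beta)\text{ to }\Back(o\alpha,o^nm\beta)&&\quad\text{in $\ell_n+2$ steps.}\label{eq:backround}
\end{alignat}
Each of the last two passages begins with a call of size $n$.
\end{lemma}

We call~\eqref{eq:outround} an \emph{outward round} and~\eqref{eq:backround} a \emph{return round}, of size $n$.

\begin{proof}
Statement~\eqref{eq:call} for a given $n$ implies the other two for the same $n$. Writing $\Rightarrow$ for its use, we have
\begin{gather*}
\Out(o\alpha,o^nm\beta)\to\Out(o^nm\beta,x\alpha)\Rightarrow\Back(o^nm\beta,x\alpha)\to\Out(\alpha,o^{n+1}m\beta),\\
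\Back(\alpha,o^{n+1}m\beta)\to\Out(o^nm\beta,y\alpha)\Rightarrow\Back(o^nm\beta,y\alpha)\to\Back(o\alpha,o^nm\beta).
\end{gather*}
We prove~\eqref{eq:call} by induction on $n$. From $\Out(o^nm\alpha,m'\beta)$, outward rounds of sizes $0,\ldots,n-1$ lead to $\Out(m\alpha,o^nm'\beta)$. One use of~\eqref{r2}, followed by return rounds of sizes $n-1,\ldots,0$, leads to $\Back(o^nm\alpha,m'\beta)$. When $n=0$, there are no rounds. In all cases, the number of steps is $\ell_n$.
\end{proof}

The next lemma concerns all configurations, including those that never occur during a passage of the form~\eqref{eq:call}.

\begin{lemma}\label{lem:everyrun}
For each $n\geq0$, every run contains a call of size $n$.
\end{lemma}

\begin{proof}
A call of size $k>n$ is followed by outward rounds of sizes $0,\ldots,k-1$, and hence by a call of size $n$. So, it suffices to obtain a contradiction from a run that contains no call of size at least $n$.

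First, no second word in this run begins with more than $n$ blanks. If a second word is $o^km\beta$ with $k>n$, then, after at most one use of~\eqref{r2}, the next step is a call of size $k$ or $k-1$. If a second word is $ooo\cdots$, then within two steps the run reaches a configuration $\Out(ooo\cdots,m\alpha)$. It then performs outward rounds of all sizes.

Second, no first word in the run begins with more than $n$ blanks. Suppose that one does. If the state is $\Out$, then $n+1$ outward rounds place $n+1$ blanks at the start of the second word. If the state is $\Back$, then return rounds continue until the second word begins with a marker, and these rounds only add blanks to the first word. Next,~\eqref{r4} or~\eqref{r5} produces a second word that begins with more than $n$ blanks. Both cases contradict the previous paragraph.

Define the \emph{width} of a configuration to be the total number of initial blanks in its two words. We have shown that all widths in the run are at most $2n$. But from any configuration of finite width $e$, Lemma~\ref{lem:rounds} and~\eqref{r2} lead to one of the form $\Back(o^em\alpha,m'\beta)$. The next configuration is $\Out(\beta,o^{e+1}m\alpha)$ or $\Back(o\beta,o^em\alpha)$, and its width exceeds $e$. So, the widths are unbounded. This contradiction completes the proof.
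\end{proof}

\begin{corollary}\label{cor:uniform}
For each $n\geq0$, there is an integer $\nu_n$ such that every run contains a call of size $n$ among its first $\nu_n$ steps.
\end{corollary}

\begin{proof}
The set of configurations is compact in the product topology. Whether the $k$th step of a run is a call of size $n$ depends only on the initial state and on finitely many symbols of the initial words. So, it is an open condition. By Lemma~\ref{lem:everyrun}, these open sets cover as $k$ varies, and we may pass to a finite subcover.
\end{proof}

\section{A Rational Vector Space with a Finite Free Resolution}\label{sec:rational}

We now turn the machine into an endomorphism. In doing so, we give the state $\Out$ a subscript $\varepsilon\in\{0,1\}$, which may rise from $0$ to $1$ at the end of any outward round. During inner calls, the subscript is stored in the marker $x$. Over $n$ rounds it has $n+1$ possible histories, and this produces a factor of $n+1$.

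Let $\Gamma_1=\Gamma_0\times\Gamma_0$. Let $U$ be the direct sum of six copies of the $\Z\Gamma_1$-module $V\otimes V$, indexed by pairs $(\mathsf S,i)$ with $\mathsf S\in\{\Out_0,\Out_1,\Back\}$ and $i\in\{1,2\}$. For $v,w\in V$, write
\[
\mathsf S^1(v,w)=v\otimes w\ \text{ in the copy }(\mathsf S,1),\qquad
\mathsf S^2(v,w)=w\otimes v\ \text{ in the copy }(\mathsf S,2).
\]
As $V$ is free over $\Lambda$, the group $U$ is torsion-free, and $\mathsf S^i(v,w)\neq0$ whenever $v$ and $w$ are nonzero.

In this section, the \emph{markers} are the letters $x_0,x_1,y$ of~\eqref{eq:letters}. Put $i'=3-i$. Define $T:U\to U$ by
\begin{align*}
T\,\Out_\varepsilon^i(ov,w)&=\Out_0^{i'}(w,x_\varepsilon v),\\
T\,\Out_\varepsilon^i(mv,w)&=\Back^i(mv,w)\qquad\text{for each marker }m,\\
T\,\Back^i(v,ow)&=\Out_0^{i'}(w,yv),\\
T\,\Back^i(v,x_\varepsilon w)&=\textstyle\sum_{\varepsilon\leq\delta\leq1}\Out_\delta^{i'}(w,ov),\\
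T\,\Back^i(v,yw)&=\Back^{i'}(ow,v).
\end{align*}
This is well-defined by~\eqref{eq:letters} and the injectivity of the letters. Each formula that interchanges $v$ and $w$ also replaces $i$ by $i'$, so the two tensor factors keep their places. Hence, $T$ is a $\Z\Gamma_1$-module homomorphism.

Define positive integers $c_n$ for $n\geq 0$ by
\[
c_n=(n+1)\prod_{k<n}c_k^2.
\]

\begin{lemma}\label{lem:weight}
For all $n\geq0$, all markers $m,m'$, all $v,w\in V$, and $i\in\{1,2\}$,
\[
T^{\ell_n}\,\Out_0^i(o^nmv,m'w)=c_n\,\Back^i(o^nmv,m'w).
\]
\end{lemma}

\begin{proof}
Assume the lemma for all $k<n$. The two computations displayed in the proof of Lemma~\ref{lem:rounds} give, for $k<n$,
\begin{align*}
T^{\ell_k+2}\,\Out_\varepsilon^i(ov,o^kmw)&=c_k\textstyle\sum_{\varepsilon\leq\delta\leq1}\Out_\delta^i(v,o^{k+1}mw),\\
T^{\ell_k+2}\,\Back^i(v,o^{k+1}mw)&=c_k\,\Back^i(ov,o^kmw).
\end{align*}
Let $c=\prod_{k<n}c_k$. The outward rounds of sizes $0,\ldots,n-1$ carry $\Out_0^i(o^nmv,m'w)$ to
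\[
c\,\Out_0^i(mv,o^nm'w)+nc\,\Out_1^i(mv,o^nm'w).
\]
One more application of $T$ gives $(n+1)c\,\Back^i(mv,o^nm'w)$. The return rounds then give $(n+1)c^2\,\Back^i(o^nmv,m'w)$, as desired.
\end{proof}

\begin{proposition}\label{prop:T}
The endomorphism $T$ is not nilpotent. For each integer $r\geq1$, some power of $T$ maps $U$ into $rU$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:weight}, $T^{\ell_n}\neq0$ for every $n$. As $\ell_n\to\infty$, the first claim follows.

For the second, put $n=r-1$, and let $\nu=\nu_n$ be given by Corollary~\ref{cor:uniform}. As an abelian group, $U$ is generated by the elements $\xi=\mathsf S^i(\alpha v,\beta w)$, where $\alpha$ and $\beta$ are words of length $\nu+n+1$ in the four letters. Fix such an element. Erase all subscripts from $\mathsf S$, $\alpha$, and $\beta$, and append any infinite tails to the two words. This gives a configuration, and hence a run.

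The five formulas for $T$ become the rules~\eqref{r1}--\eqref{r5} when subscripts and superscripts are erased. Each rule reads only initial symbols and shortens neither word by more than one symbol. So, by induction on $k\leq\nu$, the element $T^k\xi$ is a sum of terms
\[
\mathsf S'^{\,j}(\alpha'v',\beta'w')
\]
with the following properties: $(v',w')$ is $(v,w)$ or $(w,v)$; the words $\alpha'$ and $\beta'$ have length at least $\nu+n+1-k$; and erasing subscripts and appending the corresponding tails gives the configuration of the run after $k$ steps.

Choose $k\leq\nu$ such that the $k$th step of the run is a call of size $n$. In each term of $T^k\xi$, the word $\alpha'$ then begins with $o^n$ followed by a marker, and $\beta'$ begins with a marker. Further, $\mathsf S'=\Out_0$, because the last step used the first or the third formula for $T$. By Lemma~\ref{lem:weight},
\[
T^{k+\ell_n}\xi\in c_nU\subseteq rU.
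\]
As $\xi$ was an arbitrary generator, $T^{\nu+\ell_n}U\subseteq rU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:module}]
Let $\Gamma=\Gamma_1\times\langle\tau\rangle$, where $\tau$ has infinite order. This group has a finite classifying space of dimension $9$. Let
\[
U[\tau^{\pm1}]=\Z\Gamma\otimes_{\Z\Gamma_1}U=\bigoplus_{k\in\Z}\tau^kU.
\]
The $\Z\Gamma$-endomorphism $1-\tau T$ of this module is injective, since it preserves the term of lowest degree in $\tau$. Define $M$ to be its cokernel. By Proposition~\ref{prop:double} and Lemma~\ref{lem:res}, the modules $U$ and $U[\tau^{\pm1}]$ have finite free resolutions of length at most $6$, and $M$ has one of length at most $7$.

As an abelian group, $M$ is the direct limit of
\[
\cdots\to U\xrightarrow{\,T\,}U\xrightarrow{\,T\,}U\to\cdots.
\]
It is torsion-free since $U$ is, and it is divisible by Proposition~\ref{prop:T}. So, $M$ is a rational vector space. If $M$ were zero, then each element of $U$ would be killed by a power of $T$. As $U$ is finitely generated over $\Z\Gamma_1$, this would make $T$ nilpotent, contrary to Proposition~\ref{prop:T}.
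\end{proof}

\section{Moore Spaces as Universal Covers}\label{sec:moore}

From now on, $\Gamma$ and $M$ are as constructed above. A free resolution need not be the cellular chain complex of a space. Here it is, because a rational Eilenberg--Mac~Lane space has the homology of a Moore space in the stable range.

\begin{proposition}\label{prop:moore}
There is a finite complex $X$ of dimension at most $15$ with fundamental group $\Gamma$ such that $H_8(\wt X)\cong M$ as $\Z\Gamma$-modules and $\wt H_j(\wt X)=0$ for $j\neq8$.
\end{proposition}

\begin{proof}
Fix a finite free resolution $0\to F_7\to\cdots\to F_0\to M\to0$, and let $Z_k$ be the kernel of the map leaving $F_k$. Let $B$ be a finite $9$-dimensional classifying space for $\Gamma$. The group $\Gamma$ acts on a functorial model of $K(M,8)$, fixing the basepoint. Let $E=\wt B\times_\Gamma K(M,8)$, and regard $B$ as a subspace of $E$ by means of the basepoint. Then, $\wt E\simeq K(M,8)$. As $M$ is a rational vector space, we have
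\begin{equation}\label{eq:EM}
H_8(\wt E)\cong M\qquad\text{and}\qquad \wt H_j(\wt E)=0\quad\text{for all other }j<16.
\end{equation}

We construct finite complexes $B\subseteq X_0\subseteq\cdots\subseteq X_7$ and maps $f_k:X_k\to E$ extending the inclusion of $B$, such that:
\begin{enumerate}
\item the cellular chain complex of $(\wt X_k,\wt B)$ is $F_k\to\cdots\to F_0$, in degrees $8+k,\ldots,8$; and
\item the map $H_8(\wt X_k)\to H_8(\wt E)\cong M$ is induced by $F_0\to M$.
\end{enumerate}
For $X_0$, wedge onto $B$ one $8$-sphere for each basis element of $F_0$. Map each sphere to $E$ by the image of its basis element in $M\cong\pi_8(E)$.

Suppose that $X_k$ and $f_k$ have been constructed, where $k\leq6$. Using a mapping cylinder, regard $f_k$ as an inclusion. As $\wt B$ is contractible, (1), (2), and~\eqref{eq:EM} show that $H_j(\wt X_k)\to H_j(\wt E)$ is bijective for $j<8+k$, and is surjective with kernel $Z_k$ for $j=8+k$. Also, $H_{9+k}(\wt E)=0$ since $9+k<16$. By the relative Hurewicz theorem,
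\[
\pi_{9+k}(E,X_k)\cong H_{9+k}(\wt E,\wt X_k)\cong Z_k.
\]
Each basis element of $F_{k+1}$ maps into $Z_k$, and so determines a map $(D^{9+k},S^{8+k})\to(E,X_k)$, which we take to be cellular on the boundary. Attach a cell along each of these boundary maps, and use the maps of the disks to extend $f_k$. This gives $X_{k+1}$ and $f_{k+1}$.

Let $X=X_7$. By (1), the reduced homology of $\wt X$ is that of $F_*$ shifted by $8$.
\end{proof}

By Fact~\ref{fact:rational}, the finite complex $X$ already has torsion-free homotopy groups, and $\pi_8(X)\cong M\neq0$.

\section{Proof of the Main Theorem}\label{sec:main}

We first apply the reflection trick~\cite[\S 11.1]{davis} to $X$. Then, we deduce Theorems~\ref{thm:pd} and~\ref{thm:fp}.

Fix $d\geq31$. Up to homotopy, $X$ is a finite simplicial complex of dimension at most $15$, so it embeds in $\R^d$. Let $N$ be a regular neighborhood. Choose a flag PL triangulation of $\partial N$, with vertex set $S$, and lift it to $\partial\wt N$, with vertex set $\wt S$. For $s\in\wt S$, let $D_s\subseteq\partial\wt N$ be the closed star of $s$ in the barycentric subdivision. Let $W$ be the right-angled Coxeter group generated by $\wt S$, in which two generators commute when they span an edge. For $x\in\wt N$, let $W_x$ be the finite subgroup generated by $\{s\mid x\in D_s\}$. Define
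\[
\wt Y=(W\times\wt N)/\!\sim,\qquad\text{where }(g,x)\sim(g',x)\text{ if }g^{-1}g'\in W_x.
\]
This is a $d$-manifold without boundary. The group $\widehat G=W\rtimes\Gamma$ acts on it properly and cocompactly, and permutes the \emph{chambers} $g\wt N$ transitively. The stabilizer of the chamber $\wt N$ is $\Gamma$.

Let $G$ be the kernel of the homomorphism $\widehat G\to(\Z/2)^S$ that kills $\Gamma$ and sends each $s\in\wt S$ to the generator indexed by its image in $S$. Point stabilizers in $\widehat G$ are conjugates of the groups $W_x$, and these inject into $(\Z/2)^S$. So, $G$ acts freely, and $Y=G\backslash\wt Y$ is a closed manifold. It is orientable, since $N$ is orientable and each element of $G$ involves an even number of reflections.

Enumerate the countable group $W$ so that each element $g$ comes after the finitely many elements represented by proper initial segments of reduced words for $g$. For $g\neq1$, let $\sigma(g)$ be the set of $s\in\wt S$ such that $gs$ is shorter than $g$. These generators commute, so $\sigma(g)$ spans a simplex. The chamber $g\wt N$ meets the union of the earlier chambers in exactly
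\[
\bigcup_{s\in\sigma(g)}gD_s.
\]
Indeed, for $s\in\sigma(g)$ the chamber $gs\wt N$ is earlier and contains $gD_s$. Conversely, if $x$ lies in no $D_s$ with $s\in\sigma(g)$, then $g$ is the shortest element of $gW_x$. It is then an initial segment of every other element of that coset. The displayed set is contractible, since all intersections of the sets $D_s$, $s\in\sigma(g)$, are dual cells. By van Kampen's theorem and the Mayer--Vietoris sequence, $\wt Y$ is simply connected and its reduced homology is the direct sum of that of the chambers. Thus, $\wt Y$ is the universal cover of $Y$, and Proposition~\ref{prop:moore} gives
\begin{equation}\label{eq:homY}
H_8(\wt Y)\cong\Z\widehat G\otimes_{\Z\Gamma}M\qquad\text{and}\qquad\wt H_j(\wt Y)=0\quad\text{for }j\neq8.
\end{equation}

The group $H_8(\wt Y)$ is a nonzero rational vector space. So, $Y$ is not aspherical. By Fact~\ref{fact:rational}, $\wt Y$ is $\F_p$-acyclic for every $p$, and $\pi_j(Y)$ is a rational vector space for $j\geq2$. Finally, $G=\pi_1(Y)$ acts freely on a finite-dimensional $\F_p$-acyclic complex. So, it has finite cohomological dimension over $\F_p$ and contains no element of order $p$. This holds for every prime $p$, and the Main Theorem is proved. \qed

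\medskip

We close with the two group-theoretic consequences.

\begin{proof}[Proof of Theorem~\ref{thm:pd}]
We show that $G=\pi_1(Y)$ has the stated properties. The group $\widehat G$ acts on the Davis complex of $W$, which is the contractible order complex of the cosets of finite special subgroups~\cite[Chs.~7--8]{davis}. There are finitely many orbits of simplices. As $\Gamma$ permutes the simplices of $\partial\wt N$ freely, each stabilizer is finite or is conjugate to $\Gamma$. The subgroup $G$ is torsion-free and has finite index. So, its stabilizers are trivial or have finite index in conjugates of $\Gamma$. By Fact~\ref{fact:rebuild}, $G$ is of type $F$.

Let $k$ be a field of positive characteristic. Then, $\wt Y$ is $k$-acyclic, and
\[
H^j(G;kG)\cong H^j_c(\wt Y;k)\cong H_{d-j}(\wt Y;k).
\]
This is $k$ for $j=d$ and is zero otherwise. So, $G$ is a Poincar\'e duality group over $k$.

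Now, put $M'=H_8(\wt Y)$. By~\eqref{eq:homY} and Lemma~\ref{lem:res}(1), it has a free resolution of length at most $7$ over $\Z\widehat G$. Restricting to $G$ and tensoring with $\Q$, we see that $\Ext^i_{\Q G}(M',\Q G)=0$ for $i>7$. The spectral sequence
\[
\Ext^i_{\Q G}\big(H_j(\wt Y;\Q),\Q G\big)\Longrightarrow H^{i+j}(Y;\Q G)
\]
has only the rows $j=0$ and $j=8$. So, it gives exact sequences
\[
\Ext_{\Q G}^{j-9}(M',\Q G)\to H^j(G;\Q G)\to H^j(Y;\Q G)\to\Ext_{\Q G}^{j-8}(M',\Q G).
\]
Hence, $H^j(G;\Q G)\cong H^j(Y;\Q G)\cong H_{d-j}(\wt Y;\Q)$ for $j\geq17$. In particular,
\[
H^d(G;\Q G)\cong\Q\qquad\text{and}\qquad H^{d-8}(G;\Q G)\cong M'\neq0.
\]
So, $G$ is not a duality group over $\Q$. As $G$ is of type $F$, we have $H^*(G;\Z G)\otimes\Q\cong H^*(G;\Q G)$. Thus, $G$ is not a duality group over $\Z$ either.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
We use an equivariant form of the construction of Bestvina and Brady~\cite{bb}. Take $X$ to be a finite flag complex, and let $L=\wt X$. Let $A_L$ be the right-angled Artin group on $L$. Define $H$ to be the kernel of the homomorphism $A_L\rtimes\Gamma\to\Z$ that kills $\Gamma$ and sends each standard generator of $A_L$ to $1$.

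Let $\Sigma$ be the universal cover of the Salvetti complex of $A_L$. It is a contractible, finite-dimensional cube complex, on which $A_L\rtimes\Gamma$ acts with finitely many orbits of cubes. The homomorphism to $\Z$ induces an $H$-invariant Morse function $h:\Sigma\to\R$, all of whose ascending and descending links are copies of $L$. Vertex stabilizers are conjugates of $\Gamma$, and they lie in $H$. The stabilizer of any other cube fixes its lowest vertex and preserves a simplex of $L$, so it is trivial.

For integers $r\geq0$, put $\Sigma_r=h^{-1}([-r-\tfrac12,r+\tfrac12])$. By the Morse lemma~\cite[\S2]{bb}, $\Sigma_{r+1}$ is obtained from $\Sigma_r$, up to homotopy, by coning off one copy of $L$ for each vertex of height $\pm(r+1)$. As $L$ is simply connected and $\Sigma$ is contractible, $\Sigma_0$ is simply connected. Further, $H_j(\Sigma_{r+1},\Sigma_r)$ is a nonzero rational vector space for $j=9$ and vanishes for other $j$. This has two consequences.
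\begin{enumerate}
\item If $k$ is a field of positive characteristic, then each inclusion $\Sigma_r\subset\Sigma_{r+1}$ is an isomorphism on $k$-homology. So, $\Sigma_0$ is $k$-acyclic.
\item Each inclusion is injective on $H_9$, so $H_9(\Sigma_r;\Q)=0$ for all $r$. By the exact sequence of the pair, each $H_8(\Sigma_r;\Q)$ is nonzero and maps onto $H_8(\Sigma_{r+1};\Q)$.
\end{enumerate}

The cubes of $\Sigma$ cut $\Sigma_0$ into finitely many $H$-orbits of cells. Let $\Sigma'\to\Sigma_0$ be given by Fact~\ref{fact:rebuild}. Then, $H\backslash\Sigma'$ is a finite complex with fundamental group $H$, so $H$ is finitely presented. By (1), $C_*(\Sigma';k)$ is a finite free resolution of $k$ over $kH$ for each field $k$ of positive characteristic.

Suppose that $H$ is of type $FP_9$ over $\Q$. The augmented complex $C_*(\Sigma';\Q)$ consists of finitely generated free modules and is exact below degree $8$. By Schanuel's lemma~\cite[\S VIII.4]{brown}, its module of $8$-cycles is finitely generated. So, $H_8(\Sigma_0;\Q)$ is finitely generated over $\Q H$. As $\Sigma$ is contractible, this module maps to zero in some $H_8(\Sigma_r;\Q)$. That contradicts (2).
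\end{proof}

\appendix

\section{Finite Complexes with Torsion-Free Homotopy Groups}\label{app}

The results below are not used in the construction. They show that every example must have a rational universal cover, and that the fundamental group cannot be too small. We use the theorem of McGibbon and Neisendorfer~\cite{mn} in the following form: if $Z$ is a simply connected, finite-dimensional complex and $\wt H_*(Z;\F_p)\neq0$, then infinitely many homotopy groups of $Z$ contain an element of order $p$.

\begin{proposition}\label{prop:iff}
A finite complex $K$ has torsion-free homotopy groups if and only if $\wt K$ is rational.
\end{proposition}

\begin{proof}
If the homotopy groups are torsion-free, then the theorem just quoted shows that $\wt K$ is $\F_p$-acyclic for every $p$. Conversely, suppose that $\wt K$ is rational. Then, the higher homotopy groups are torsion-free by Fact~\ref{fact:rational}. The fundamental group is torsion-free since it has finite cohomological dimension over every $\F_p$.
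\end{proof}

Hall~\cite{hall} proved that a finitely generated module over the integral group ring of a polycyclic group contains a free abelian subgroup whose quotient is a torsion group involving only finitely many primes.

\begin{corollary}
A finite complex with virtually polycyclic fundamental group and torsion-free homotopy groups is aspherical.
\end{corollary}

\begin{proof}
After passing to a finite cover, we may assume that the complex $K$ has polycyclic fundamental group. The integral group ring is then Noetherian, so each $\wt H_j(\wt K)$ is a finitely generated module. It is also a rational vector space, by Proposition~\ref{prop:iff}. Suppose that it is nonzero. Then, the free abelian subgroup given by Hall's theorem is nonzero. If $e$ is a basis element of that subgroup, then $e/p$ has order $p$ in the quotient for every prime $p$. This is a contradiction. So, $\wt K$ is acyclic and hence contractible.
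\end{proof}

\end{document}
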